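\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{mainthm}{Main result}
\newtheorem*{randSZ}{Multiplicity Schwartz-Zippel lemma for random sets}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\enc}{\mathsf{Enc}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}

\title{Decoding Multiplicity Codes up to Capacity\\ via a Schwartz-Zippel Lemma for Random Sets}
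\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The multiplicity Schwartz-Zippel lemma shows that an $m$-variate multiplicity code of rate $R$ has relative distance about $1-R^{1/m}$. No decoder can correct more worst-case errors than this, even with a short list. Shannon's limit for random errors is the much larger quantity $1-R$.

We show that multiplicity codes reach Shannon's limit with a polynomial-time decoder. For every $m$ and $\eps$, once the multiplicity parameter and the grid are large enough, the decoder corrects a $1-R-\eps$ fraction of random errors, on an arbitrary product set over an arbitrary finite field. In large characteristic an adversary may choose the values of the errors, and we then recover a list of constant size. Both results extend to the optimal trade-off between randomly and adversarially placed errors.

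The main ingredient is a multiplicity Schwartz-Zippel lemma for random sets. With high probability, a random subset $S$ of any grid satisfies $\sum_{\va\in S}\mult(P,\va)\le(1+o(1))\deg(P)\,|S|^{1-1/m}$ for all non-zero polynomials $P$ at once. This is optimal, and it is the asymptotic form of Nagata's inequality. The proof uses no symmetry of the grid.
\end{abstract}

\section{Introduction}

In one variable, the degree of a polynomial bounds the number of its roots, counted with multiplicity. The \emph{multiplicity Schwartz-Zippel lemma} of Dvir, Kopparty, Saraf and Sudan~\cite{DKSS} carries this count over to grids. If $T\subseteq\F$ has $n$ elements and $P$ is a non-zero $m$-variate polynomial of degree at most $d$, then
\begin{equation}\label{eq:dkss}
\sum_{\va\in T^m}\mult(P,\va)\le d\,n^{m-1}.
\end{equation}
So $P$ vanishes to order $s$ on at most a $\delta:=d/(sn)$ fraction of the grid.

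Products of parallel hyperplanes show that this is tight, but their zero sets are highly structured. Counting coefficients suggests that, for large $s$, an unstructured set should force $P=0$ as soon as its density exceeds $\delta^m$. In this paper we prove that the count is correct for random subsets of any grid, and we turn this fact into a decoding algorithm.

\subsection{The coding theoretic context and main theorem}

The multiplicity code of Kopparty, Saraf and Yekhanin~\cite{KSY} encodes $P$ by listing its derivatives of order less than $s$ at every point of $T^m$. These codes combine high rate with local decodability, and their local decoders use fewer queries as $m$ grows. For large $s$ the rate $R$ is close to $\delta^m$. By \eqref{eq:dkss}, the relative distance is $1-\delta\approx1-R^{1/m}$.

Work on decoding these codes has been directed at this distance. On arbitrary grids, Kim and Kopparty~\cite{KK} decoded from half the distance when $s=1$, and Bhandari, Harsha, Kumar and Shankar~\cite{BHKSh} did so for every constant $s$. Kopparty~\cite{Kop} gave list decoders for $T=\F$. Bhandari, Harsha, Kumar and Sudan~\cite{BHKSu} list decoded up to the full distance on arbitrary grids, for large $s$ and large characteristic. In one variable, a recent breakthrough of Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ} reaches the full distance even for $s=1$, again in large characteristic; see also~\cite{Jer,HKS}. Beyond the distance there are exponentially large lists, so worst-case decoding has to stop there.

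For $m\ge2$, this leaves a wide gap to Shannon's limit of $1-R$ for random errors. A code with $m=10$ and rate $1/2$ has distance below $0.07$, whereas Shannon's limit is $0.5$. The corresponding question for binary Reed-Muller codes has a long history. They are now known to achieve capacity~\cite{KKMPSU,RP,AS}, by arguments that rely on their large symmetry group and give no efficient algorithm for errors. The algebraic decoder of Saptharishi, Shpilka and Volk~\cite{SSV} does not reach capacity at constant rate. A general grid has almost no symmetry. To our knowledge, multiplicity codes with $m\ge2$ were not known to achieve capacity, even for erasures and even with unbounded computation.

We show that they achieve it in polynomial time.

\begin{mainthm}
There is an absolute constant $C$ for which the following holds. Let $m\ge2$, $0<\eps<1$, $s\ge Cm^4/\eps^3$ and $n\ge(m/\eps)^{Cm}$. Let $T$ be any set of size $n$ in any finite field, let $d<sn$, and let $R$ be the rate of the multiplicity code with these parameters. Suppose that each symbol of a codeword is independently replaced by a uniformly random symbol with probability $p\le1-R-\eps$. Then a deterministic polynomial-time algorithm recovers the message with probability at least $1-\exp(-n/(m/\eps)^{Cm})$.
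\end{mainthm}

The exponent in the running time is an absolute constant, so $m$ and $s$ may grow with $n$. We also prove two extensions.
\begin{itemize}
\item \emph{Adversarial locations.} An adversary may first mark any set of coordinates for corruption, sparing a $\beta$ fraction. The random noise then spares an $\alpha$ fraction of what is left. The decoder succeeds if $\min\{\alpha\beta,\beta^m\}\ge R+\eps$ (Theorem~\ref{thm:unique}). This condition is optimal up to $\eps$.
\item \emph{Adversarial values.} In large characteristic, and for larger $s$, the adversary may also choose the values of all the errors after seeing their locations. Under the same condition we find a list of constant size that contains the message (Theorem~\ref{thm:list}). The case $\alpha=1$ recovers the radius of~\cite{BHKSu}, and the case $\beta=1$ is capacity.
\end{itemize}

\subsection{A Schwartz-Zippel lemma for random sets}

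These results rest on the following statement, which holds over every field. Lemma~\ref{lem:randomSZ} is the precise version.

\begin{randSZ}
Let $S$ contain each point of $T^m$ independently with probability $\alpha$, and let $\lambda=\alpha^{1/m}n$, so that $S$ has about $\lambda^m$ points. Suppose that $\lambda$ is large in terms of $m$ and $\eps$. Then, except with probability $\exp(-\Omega_{m,\eps}(\lambda))$, every non-zero polynomial $P$ satisfies
\[
\sum_{\va\in S}\mult(P,\va)\le(1+\eps)\deg(P)\,\lambda^{m-1}.
\]
\end{randSZ}

In other words, a random subset of a grid obeys the same bound as a full grid with the same number of points. No set can do better: for every $S$ and $s$, counting coefficients gives a non-zero polynomial of degree at most $(s+m)|S|^{1/m}$ that vanishes to order $s$ on $S$.

Nagata~\cite{Nag} conjectured an inequality of this form, without the factor $1+\eps$, for ten or more generic points of the complex plane. Iarrobino~\cite{Iar} extended the conjecture to higher dimensions. For generic points the version with $1+\eps$ is classical, since generic points can be moved until they lie on a grid. The points of $S$ cannot be moved, and our proof is probabilistic instead.

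\subsection{Further discussion and open problems}

\begin{description}
\item[Small multiplicities.] The lemma holds for all multiplicities, so for every $s$ it corrects a $1-\delta^m-\eps$ fraction of random erasures. This approaches capacity only as $s$ grows, and our decoders for errors also need large $s$. We do not settle the Reed-Muller case $s=1$, where the rate is about $\delta^m/m!$.
\item[Small characteristic.] Our main result holds in every characteristic, but our decoder for adversarial values does not. We do not know the correct threshold for adversarial values in small characteristic.
\item[Faster algorithms.] Our decoders solve general linear systems. Can capacity be reached in near-linear time?
\end{description}

\subsection{Organization}

Section~\ref{sec:overview} outlines the proofs. Section~\ref{sec:prelims} defines the codes and the error model and states the theorems. Section~\ref{sec:random} proves the lemma for random sets. Sections~\ref{sec:unique} and~\ref{sec:list} give the two decoders. They use only one statement from Section~\ref{sec:random}, namely Lemma~\ref{lem:robust}.

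\section{Overview of algorithm}\label{sec:overview}

\subsection{Why random sets satisfy the lemma}

Take $m=2$. A fixed curve of degree $t$ meets the grid at most $tn$ times, counted with multiplicity. It therefore meets $S$ at most $\alpha tn$ times in expectation, well below the $\sqrt\alpha\,tn$ that the lemma allows. The difficulty is that there are far too many curves for a union bound.

However, few curves can violate the lemma \emph{for the same set $S$}. Give each irreducible curve the vector of its multiplicities on $S$, divided by its degree. By B\'ezout's theorem, the vectors of two distinct curves have inner product at most $1$. The vector of a violating curve has inner product more than $1+\eps$ with the normalized all-ones vector. The calculation behind the Johnson bound then leaves only polynomially many violating curves.

Now hide a small random part of $S$ and reveal the rest. A curve that violates the lemma for $S$ still does so, with a smaller margin, for the revealed part. So it lies on a short list that does not depend on the hidden points. A union bound over this list shows that the curve collects hidden points at a rate of at most about $\alpha$. But the hidden points are a random sample of $S$, so it collects them at a rate above $\sqrt\alpha$. This is a contradiction. The two-round exposure is in the spirit of the double sampling of Vapnik and Chervonenkis~\cite{VC}.

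For $m>2$ we must control varieties of all dimensions, and varieties that pass through too many points can move in infinite families. Such a family lies in a variety of larger dimension that also passes through too many points. We therefore work with an offending variety of the largest possible dimension, and show that it lies on a short list. This step is a quantitative form of an argument familiar from ampleness criteria~\cite{CP,Laz}.

\subsection{From erasures to errors}

Following Guruswami and Wang~\cite{GW} and~\cite{BHKSu}, we interpolate a linear differential operator $\cD$, with coefficients of low degree, that annihilates the received word. If $P$ is the message, then $\cD P$ has degree little more than $d$ and vanishes to order nearly $s$ at the intact points. The lemma for random sets gives $\cD P=0$.

In large characteristic, these equations confine $P$ to a space of constant dimension, and we prune it as in~\cite{KRSW}. In small characteristic the solution space can be huge, so we do not solve the equations at all. Instead we interpolate $\cD$ with one block of coordinates held out, and use $\cD$ to \emph{test} the symbols in that block. Correct symbols pass, and random symbols almost always fail. The few errors that survive are removed by the Welch-Berlekamp method~\cite{WB}. Exploiting random error values through linear algebra goes back to the decoding of interleaved Reed-Solomon codes~\cite{BKY,CS}.

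\section{Multiplicity codes and main result}\label{sec:prelims}

\subsection{Notation}

\begin{itemize}
\item Throughout, $m\ge2$. Boldface letters denote $m$-tuples, and $|\ve|=\sum_ie_i$.
\item The Hasse derivative $\partial_\ve P$ is the coefficient of $\vz^\ve$ in $P(\vx+\vz)$. The multiplicity $\mult(P,\va)$ is the largest $k$ with $P(\va+\vz)\in\langle\vz\rangle^k$.
\item A \emph{random $\alpha$-subset} of $X$ contains each element of $X$ independently with probability $\alpha$.
\item $C$ denotes a sufficiently large absolute constant. It may increase from one statement to the next.
\item We use the Chernoff bounds for a sum $Y$ of independent $[0,1]$-valued variables and $0<\gamma\le1$. If $\mathbb{E}Y\le M$, then $\Pr[Y\ge(1+\gamma)M]\le e^{-\gamma^2M/3}$. If $\mathbb{E}Y\ge M$, then $\Pr[Y\le(1-\gamma)M]\le e^{-\gamma^2M/2}$.
\end{itemize}

\subsection{Multiplicity code}

\begin{definition}[multiplicity code]
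Let $T\subseteq\F$ have size $n$, and let $d<sn$. The encoding of $P\in\F_{\le d}[\vx]$ is the function $\enc(P)\colon T^m\to\F_{<s}[\vz]$ given by
\[
\enc(P)(\va)=P(\va+\vz)\bmod\langle\vz\rangle^s .
\]
\end{definition}

The encoding is injective by \eqref{eq:dkss}. A codeword consists of $N:=n^m\binom{s+m-1}{m}$ field elements. With $\delta=d/(sn)$, the rate satisfies
\begin{equation}\label{eq:rate}
R=\frac{\binom{d+m}{m}}{N}=\prod_{i=1}^m\frac{d+i}{n(s+i-1)}\ \ge\ \delta^m-\frac{m^2}{2s}.
\end{equation}

\subsection{Error patterns and robust sets}

We describe an error pattern by its set $I$ of \emph{intact} coordinates.

\begin{definition}[$(\alpha,\beta)$-random set]
Fix any $X\subseteq T^m$ of size $\beta n^m$. A random $\alpha$-subset of $X$ is called an \emph{$(\alpha,\beta)$-random set}.
\end{definition}

The decoders are not told $X$, $\alpha$ or $\beta$. They need only the following deterministic property of $I$.

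\begin{definition}[robust set]
A set $I\subseteq T^m$ is \emph{$\eta$-robust} if every non-zero polynomial of degree at most $d+\eta sn$ has multiplicity less than $(1-\eta)s$ at more than $\eta n^m$ points of $I$.
\end{definition}

\subsection{Main result}

In both theorems, $0<\eps<1$ and $n\ge\Gamma:=(m/\eps)^{Cm}$, and $I$ is an $(\alpha,\beta)$-random set with
\begin{equation}\label{eq:region}
\min\{\alpha\beta,\ \beta^m\}\ge R+\eps .
\end{equation}
Running times count field operations.

\begin{theorem}[random error values]\label{thm:unique}
Let $\F$ be finite and $s\ge Cm^4/\eps^3$. Let $P\in\F_{\le d}[\vx]$. Let $f$ equal $\enc(P)$ on $I$ and consist of independent uniformly random symbols elsewhere. On input $f$, Algorithm~\ref{alg:unique} runs in time $N^{O(1)}$ and outputs $P$ with probability at least $1-e^{-n/\Gamma}$.
\end{theorem}

The case $\beta=1$ is the main result of the introduction.

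\begin{theorem}[arbitrary error values]\label{thm:list}
Let $\F$ have characteristic zero or greater than $d$, and let $s\ge(m/\eps)^{Cm}$. On every input, Algorithm~\ref{alg:list} runs in time $N^{O_{m,\eps}(1)}$ and outputs $O_{m,\eps}(1)$ polynomials. With probability at least $1-e^{-n/\Gamma}$, the set $I$ has the following property. For every $P\in\F_{\le d}[\vx]$ and every $f$ that equals $\enc(P)$ on $I$, the output on $f$ contains $P$.
\end{theorem}

\begin{remark}[optimality]
Suppose that $\alpha\beta\le R-\eps$. Then with high probability the intact symbols hold $\Omega(\eps N)$ fewer field elements than the message. Suppose instead that $\beta^m\le R-\eps$, so that $\beta\le\delta-\eps/m+o(1)$. Place $X$ inside $\lceil\beta n\rceil$ parallel hyperplanes. Every multiple of the $s$-th power of their product vanishes to order $s$ on $X$. In both cases exponentially many codewords agree on $I$, so decoding is impossible even if $I$ is revealed.
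\end{remark}

\section{The multiplicity Schwartz-Zippel lemma for random sets}\label{sec:random}

Degrees and multiplicities do not change when the field is extended, so in this section $\F$ is algebraically closed. We regard $\F^m$ as a subset of $\PP^m$. A \emph{variety} is a reduced and irreducible closed subvariety of $\PP^m$ of dimension at least $1$, possibly $\PP^m$ itself. A \emph{curve} is a variety of dimension $1$.

\subsection{A notion of weight and its properties}

Let $\mult_\va Z$ be the Hilbert-Samuel multiplicity of a variety $Z$ at $\va$. It is zero if $\va\notin Z$, and it is always at most $\deg Z$. For the hypersurface defined by an irreducible polynomial $F$, it equals $\mult(F,\va)$. Let $\fm_{Z,\va}$ be the maximal ideal of the local ring of $Z$ at $\va$. A homogeneous form \emph{vanishes to order $k$ along $Z$ at $S$} if its dehomogenization lies in $\fm_{Z,\va}^k$ for every $\va\in S\cap Z$.

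\begin{definition}[weight]
For a finite set $S$ and a variety $Z$, let
\[
w_S(Z)=\frac1{\deg Z}\sum_{\va\in S}\mult_\va Z,
\qquad\text{and let}\qquad
\rho(S)=\sup_{\text{curves }Y}w_S(Y).
\]
\end{definition}

Thus $w_S(\PP^m)=|S|$, and each point contributes at most $1$ to any weight. The number $\rho(S)$ is the reciprocal of the Seshadri constant of $S$. We use two standard facts, both valid in every characteristic.

\begin{fact}[{\cite[\S4.3]{Ful}, \cite[\S5.1]{Laz}}]\label{fact:blowup}
On the blow-up of $\PP^m$ at $S$, let $H$ be the pull-back of a hyperplane, and let $E$ be the sum of the exceptional divisors. If $Z$ has dimension $j$ and strict transform $\widetilde Z$, then
\[
(t_1H-k_1E)\cdots(t_jH-k_jE)\cdot\widetilde Z=\bigl(t_1\cdots t_j-k_1\cdots k_j\,w_S(Z)\bigr)\deg Z .
\]
\end{fact}

\begin{fact}[Kleiman~\cite{Kle}]\label{fact:kleiman}
Let $L$ be a Cartier divisor on a projective variety, with non-negative degree on every curve. Then $L^{\dim Y}\cdot Y\ge0$ for every subvariety $Y$.
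\end{fact}

\begin{lemma}\label{lem:bezout}
Let $\rho\ge\rho(S)$ be a positive integer, and let $Z$ be a variety of dimension $j$.
\begin{enumerate}
\item[(a)] $w_S(Z)\le\rho^j$.
\item[(b)] Suppose that a form of degree $t$ vanishes to order $k\ge1$ along $Z$ at $S$, but is not identically zero on $Z$. Then $w_S(Z)\le(t/k)\rho^{j-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=\rho H-E$. It has non-negative degree on strict transforms of curves, by Fact~\ref{fact:blowup} with $j=1$. It has positive degree on curves inside $E$. So Fact~\ref{fact:kleiman} applies. Part (a) is the inequality $L^j\cdot\widetilde Z\ge0$.

For (b), note that the ideals $\fm_{Z,\va}$ generate the ideal of $E$ on $\widetilde Z$. The form therefore gives a non-zero section of $tH-kE$ on $\widetilde Z$, whose divisor is effective. Hence $(tH-kE)\cdot L^{j-1}\cdot\widetilde Z\ge0$, and Fact~\ref{fact:blowup} gives the bound.
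\end{proof}

For $j=1$, part (b) does not involve $\rho$ at all. A curve that meets $T^m$ has some non-constant coordinate $x_i$, and applying (b) to $\prod_{u\in T}(x_i-u)$ gives $\rho(T^m)\le n$. By part (a),
\begin{equation}\label{eq:grid}
w_{T^m}(Z)\le n^{\dim Z}\qquad\text{for every variety }Z.
\end{equation}

\subsection{Few varieties have nearly maximal weight}

We first reduce to hypersurfaces, where dimensions can be counted exactly.

\begin{claim}\label{clm:project}
Let $W$ be a variety of dimension $i<m$, and let $S$ be finite. There is a linear projection $\varphi$ to $\PP^{i+1}$, defined on all of $W$, such that $W'=\varphi(W)$ is a hypersurface, $\deg W'\le\deg W$, and $w_{\varphi(S\cap W)}(W')=w_S(W)$.
\end{claim}

\begin{proof}
If $i=m-1$, take the identity. Otherwise, for $\va\in S\cap W$, let $J_\va$ be the closure of the union of the lines joining $\va$ to the other points of $W$. It has dimension at most $i+1$, and it contains the tangent cone of $W$ at $\va$. Choose a linear space $\Pi$ of dimension $m-i-2$ that misses $W$ and every $J_\va$. Let $\varphi$ be the projection from $\Pi$. It is finite on $W$, of some degree $g$, and $\deg W=g\deg W'$.

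Every line through $\va$ in the span of $\va$ and $\Pi$ meets $\Pi$. This span therefore meets $J_\va$ only in $\va$. It follows that $\va$ is the only point of $W$ above $\varphi(\va)$. It also follows that the linear forms defining the span meet the tangent cone only in its vertex. These forms generate the pull-back of $\fm_{W',\varphi(\va)}$. So that pull-back is a reduction of $\fm_{W,\va}$, and the two ideals have the same multiplicity. The projection formula for multiplicities~\cite[\S4.3]{Ful} now gives $\mult_\va W=g\mult_{\varphi(\va)}W'$. The factor $g$ cancels in the weight.
\end{proof}

\begin{lemma}[cutting a light variety]\label{lem:cut}
Let $\rho$ be a positive integer, let $0<\tau<1$, and put $c_\tau=1+2m(m+2)/\tau$. Let $W$ be a variety of dimension $i$ with $w_S(W)\le(1-\tau)\rho^i$. Then there are integers $k\ge1$ and $t$ with
\[
t\le\Bigl(1-\frac{\tau}{2m}\Bigr)\rho k\qquad\text{and}\qquad t\le c_\tau\,\rho\deg W,
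\]
and a form of degree $t$ that vanishes to order $k$ along $W$ at $S$ but is not identically zero on $W$.
\end{lemma}

\begin{proof}
Let $\Delta=\deg W$, and set
\[
k=\Bigl\lceil\frac{2m(\Delta+m+1)}{\tau}\Bigr\rceil,\qquad
t=\Delta+1+\Bigl\lfloor\Bigl(1-\frac\tau m\Bigr)\rho(k+m)\Bigr\rfloor .
\]
Then $t\le(1-\tau/m)\rho k+\rho(\Delta+m+1)\le(1-\tau/(2m))\rho k$. Also $k\le c_\tau\Delta$. This gives both bounds on $t$. Since $(1-\tau/m)^i\ge1-\tau$, we have
\begin{equation}\label{eq:count}
(t-\Delta)^i>w_S(W)\,(k+m)^i .
\end{equation}

If $W=\PP^m$, then \eqref{eq:count} gives $\binom{t+m}{m}>|S|\binom{k+m-1}{m}$, and the form exists by linear algebra. Otherwise, take $\varphi$ and $W'$ from Claim~\ref{clm:project}, and let $\Delta'=\deg W'$. Modulo the equation of $W'$, the forms of degree $t$ make up a space of dimension
\[
\binom{t+i+1}{i+1}-\binom{t-\Delta'+i+1}{i+1}=\sum_{u=0}^{\Delta'-1}\binom{t-u+i}{i}\ge\frac{\Delta'(t-\Delta)^i}{i!}.
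\]
At a point where $W'$ has multiplicity $\mu$, the local ring modulo the $k$-th power of its maximal ideal has dimension
\[
\binom{k+i}{i+1}-\binom{k-\mu+i}{i+1}\le\mu\binom{k+i-1}{i}\le\frac{\mu(k+m)^i}{i!}.
\]
Here we used $\mu\le\Delta\le k$. Summing over $\varphi(S\cap W)$ gives at most $\Delta'w_S(W)(k+m)^i/i!$ linear conditions. By \eqref{eq:count}, some form that is not identically zero on $W'$ satisfies all of them. Its pull-back by $\varphi$ is the form we need.
\end{proof}

\begin{lemma}[short list]\label{lem:list}
Let $\rho\ge\rho(S)$ be a positive integer, $1\le j<m$ and $0<\tau<1$. Suppose that $w_S(W)\le(1-\tau)\rho^{\dim W}$ for every variety $W$ of dimension greater than $j$. Then at most $(c_\tau\rho)^{2^m}$ varieties $Z$ of dimension $j$ satisfy
\begin{equation}\label{eq:listed}
w_S(Z)>\Bigl(1-\frac{\tau}{2m}\Bigr)\rho^j .
\end{equation}
\end{lemma}

\begin{proof}
For $i=m,m-1,\dots,j$ we construct a finite family $\mathcal W_i$ of $i$-dimensional varieties, such that every $Z$ as in \eqref{eq:listed} lies in one of them. Let $\Delta_i$ be the sum of their degrees. We start with $\mathcal W_m=\{\PP^m\}$.

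Let $i>j$ and $W\in\mathcal W_i$, and let $F_W$ be the form given by Lemma~\ref{lem:cut}. If $Z\subseteq W$, then $F_W$ also vanishes to order $k$ along $Z$ at $S$. If moreover $Z$ satisfies \eqref{eq:listed}, then Lemma~\ref{lem:bezout}(b) forces $F_W$ to be identically zero on $Z$. So we may let $\mathcal W_{i-1}$ consist of the irreducible components of the sets $W\cap\{F_W=0\}$.

B\'ezout's theorem gives $\Delta_{i-1}\le c_\tau\rho\,\Delta_i^2$. Since $\Delta_m=1$, we get $\Delta_j\le(c_\tau\rho)^{2^m}$. Each $Z$ has dimension $j$, so it is itself a member of $\mathcal W_j$.
\end{proof}

\subsection{Expected weights control all weights}

The next theorem applies to an arbitrary finite set of points.

\begin{theorem}\label{thm:sampling}
Let $0<\eps\le1$ and $\lambda\ge\Gamma:=(m/\eps)^{Cm}$. Let $S$ be a random $\alpha$-subset of a finite set $X\subseteq\F^m$. Suppose that $\alpha\,w_X(Z)\le\lambda^{\dim Z}$ for every variety $Z$. Then
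\[
\Pr[\rho(S)>(1+\eps)\lambda]\le e^{-\lambda/\Gamma}.
\]
\end{theorem}

\begin{proof}
Set $\tau_m=\eps/8$, and $\tau_j=\tau_{j+1}/(8m)$ for $1\le j<m$. Let $\theta=\tau_1$, so that $1/\theta=(m/\eps)^{O(m)}$.

The hypothesis for $Z=\PP^m$ says that $\mathbb{E}|S|\le\lambda^m$. So $|S|\le(1+\eps/4)\lambda^m$, except with probability $e^{-\eps^2\lambda/48}$. Call $S$ \emph{bad} if this size bound holds and $\rho(S)>(1+\eps)\lambda$. It remains to bound the probability that $S$ is bad.

\medskip\noindent\emph{Choosing a witness.}
Let $S$ be bad, and let $\rho=\lceil\rho(S)\rceil$. Call a variety $Z$ \emph{heavy} if
\[
w_S(Z)>(1-\tau_{\dim Z})\,\rho^{\dim Z}.
\]
Some curve has weight more than $\rho-1\ge(1-\tau_1)\rho$, so it is heavy. The space $\PP^m$ is not heavy, since $|S|/\rho^m\le(1+\eps/4)/(1+\eps)\le1-\tau_m$. Fix a heavy variety $Z$ of the largest possible dimension $j$, chosen as a function of $S$. Then $1\le j<m$ and $w_S(Z)\ge\lambda$. Moreover,
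\begin{equation}\label{eq:light}
w_S(W)\le(1-\tau_{j+1})\,\rho^{\dim W}\qquad\text{whenever }\dim W>j.
\end{equation}

\medskip\noindent\emph{Two rounds of sampling.}
Generate $S$ as $S'\cup S''$, where $S'$ is a random $\alpha'$-subset of $X$ and $S''$ is an independent random $\theta\alpha$-subset of $X$. Here $(1-\alpha')(1-\theta\alpha)=1-\alpha$, which gives $\alpha'\ge(1-\theta)\alpha$.

Condition on a bad $S$. Each point of $S$ then lies in $S''$ with probability $\theta$, and in $S'$ with probability at least $1-\theta$. Different points behave independently. Since $w_S(Z)\ge\lambda$ and $\theta^3\lambda$ is large, the Chernoff bound shows that with probability at least $1/2$ both
\[
w_{S'}(Z)\ge(1-2\theta)\,w_S(Z)\qquad\text{and}\qquad w_{S''}(Z)\ge(1-\theta)\,\theta\,w_S(Z).
\]
As $Z$ is heavy and $\theta\le\tau_j\le\eps/(64m)$, these inequalities imply
\begin{align}
w_{S'}(Z)&>(1-3\tau_j)\rho^j\ge\Bigl(1-\frac{\tau_{j+1}}{2m}\Bigr)\rho^j,\label{eq:first}\\
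w_{S''}(Z)&\ge\Bigl(1-\frac{\eps}{16}\Bigr)\theta\rho^j.\label{eq:second}
\end{align}
Weights only decrease on passing to a subset. So by \eqref{eq:light}, the set $S'$ satisfies the hypotheses of Lemma~\ref{lem:list} with parameters $(\rho,j,\tau_{j+1})$.

For integers $\rho\ge(1+\eps)\lambda$ and $1\le j<m$, let $\mathcal E_{\rho,j}$ be the event that $S'$ satisfies these hypotheses and that some $j$-dimensional variety satisfies both \eqref{eq:first} and \eqref{eq:second}. We have shown that
\[
\Pr[S\text{ is bad}]\le2\sum_{\rho,j}\Pr[\mathcal E_{\rho,j}].
\]

\medskip\noindent\emph{The union bound.}
Fix $\rho$ and $j$, and now condition on a set $S'$ that satisfies the hypotheses. By Lemma~\ref{lem:list}, at most $(c_\theta\rho)^{2^m}$ varieties satisfy \eqref{eq:first}. The set $S''$ is independent of this list. For each $Z$ on the list,
\[
\mathbb{E}\,w_{S''}(Z)=\theta\alpha\,w_X(Z)\le\theta\lambda^j\le(1-\eps/2)\,\theta\rho^j .
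\]
The threshold in \eqref{eq:second} exceeds the last quantity by a factor of at least $1+\eps/4$. So \eqref{eq:second} holds with probability at most $e^{-b\rho}$, where $b=\eps^2\theta/96$. Therefore
\[
\Pr[\rho(S)>(1+\eps)\lambda]\le e^{-\eps^2\lambda/48}+2m\sum_{\rho\ge\lambda}(c_\theta\rho)^{2^m}e^{-b\rho}.
\]
The numbers $c_\theta$, $2^m$ and $1/b$ are all at most $(m/\eps)^{O(m)}$. For large $C$, the right-hand side is thus at most $e^{-b\lambda/4}\le e^{-\lambda/\Gamma}$.
\end{proof}

\subsection{Random subsets of a grid}

\begin{lemma}[multiplicity Schwartz-Zippel lemma for random sets]\label{lem:randomSZ}
Let $0<\eta\le1$, and let $S$ be an $(\alpha,\beta)$-random set with $\alpha\le\beta^{m-1}$. Suppose that $\lambda:=(\alpha\beta)^{1/m}n$ is at least $\Gamma:=(m/\eta)^{Cm}$. With probability at least $1-e^{-\lambda/\Gamma}$, we have $|S|\ge(1-\eta)\lambda^m$, and every non-zero polynomial $F$ satisfies
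\[
\sum_{\va\in S}\mult(F,\va)\le(1+\eta)\deg(F)\,\lambda^{m-1}.
\]
\end{lemma}

\begin{proof}
We check the hypothesis of Theorem~\ref{thm:sampling}. In dimension $m$ we have $\alpha|X|=\lambda^m$. For $j<m$ we have $\alpha^{m-j}\le\alpha\le\beta^{m-1}\le\beta^j$, which rearranges to $\alpha\le(\alpha\beta)^{j/m}$. So \eqref{eq:grid} gives $\alpha\,w_X(Z)\le\alpha n^j\le\lambda^j$ for every $Z$ of dimension $j$.

Apply the theorem with $\eps=\eta/(4m)$. Outside its failure event, the integer $\rho=\lceil(1+\eps)\lambda\rceil$ satisfies $\rho(S)\le\rho\le(1+2\eps)\lambda$. By Lemma~\ref{lem:bezout}(a), every irreducible hypersurface has weight at most $\rho^{m-1}\le(1+\eta)\lambda^{m-1}$. Summing over the irreducible factors of $F$ gives the inequality. The bound on $|S|$ is a Chernoff bound.
\end{proof}

\begin{lemma}[random sets are robust]\label{lem:robust}
Let $s\ge m^2/\eps$, $n\ge\Gamma:=(m/\eps)^{Cm}$ and $\eta=\eps/(20m)$. An $(\alpha,\beta)$-random set $I$ that satisfies \eqref{eq:region} is $\eta$-robust with probability at least $1-e^{-n/\Gamma}$.
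\end{lemma}

\begin{proof}
Let $\alpha_0=\min\{\alpha,\beta^{m-1}\}$ and $\nu=\alpha_0\beta$. By \eqref{eq:rate} and \eqref{eq:region}, we have $\nu\ge\delta^m+\eps/2$. Keep each point of $I$ with probability $\alpha_0/\alpha$, to obtain an $(\alpha_0,\beta)$-random set $S\subseteq I$. Apply Lemma~\ref{lem:randomSZ} to $S$, with $\lambda=\nu^{1/m}n\ge\eps n$, and suppose that its conclusion holds.

Suppose that $I$ is not $\eta$-robust. Then some $F\ne0$ of degree at most $(\delta+\eta)sn$ has multiplicity at least $(1-\eta)s$ at all but $\eta n^m$ points of $S$. Dividing the inequality of Lemma~\ref{lem:randomSZ} by $sn^m$ gives
\[
\nu-3\eta\le(1-\eta)\bigl((1-\eta)\nu-\eta\bigr)\le(1+\eta)(\delta+\eta)\,\nu^{1-1/m}\le\delta\nu^{1-1/m}+3\eta .
\]
By the AM-GM inequality, $\delta\nu^{1-1/m}\le\bigl(\delta^m+(m-1)\nu\bigr)/m\le\nu-\eps/(2m)$. Hence $\eps/(2m)\le6\eta$, which contradicts the choice of $\eta$.
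\end{proof}

\section{Decoder for random error values}\label{sec:unique}

For the rest of the paper, $\eta=\eps/(20m)$.

\subsection{Differential operators}

Fix $0<\gamma\le\eta$ and an integer $r$ with $m\le r\le\eta s$. Put $\sigma=s-r$. An \emph{operator} is an expression
\[
\cD=\sum_{|\ve|\le r}B_\ve(\vx)\,\partial_\ve,\qquad\deg B_\ve\le\gamma sn .
\]
At a point $\va$, it acts on a symbol $u\in\F_{<s}[\vz]$ by
\[
\cD_\va(u)=\sum_{\ve}B_\ve(\va+\vz)\,\partial_\ve u\ \bmod\langle\vz\rangle^\sigma .
\]
The derivative $\partial_\ve$ commutes with translations and maps $\langle\vz\rangle^s$ into $\langle\vz\rangle^\sigma$. Hence
\begin{equation}\label{eq:local}
\cD_\va\bigl(\enc(P)(\va)\bigr)=(\cD P)(\va+\vz)\bmod\langle\vz\rangle^\sigma .
\end{equation}
We say that $\cD$ \emph{annihilates $f$ at $\va$} if $\cD_\va(f(\va))=0$.

\begin{claim}\label{clm:exists}
Let $A$ be a set of at least $\gamma^{-m}$ multi-indices, each of order at most $r$. For every word $f$ there is a non-zero operator that annihilates $f$ at all points of $T^m$ and has $B_\ve=0$ for $\ve\notin A$.
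\end{claim}

\begin{proof}
There are $|A|\binom{\lfloor\gamma sn\rfloor+m}{m}>(sn)^m/m!$ unknown coefficients. Since $r\ge m$, there are $n^m\binom{\sigma+m-1}{m}\le(sn)^m/m!$ homogeneous linear constraints.
\end{proof}

\begin{claim}\label{clm:kills}
Let $I$ be $\eta$-robust, and let $f=\enc(P)$ on $I$. If $\cD$ annihilates $f$ at all but at most $\eta n^m$ points of $T^m$, then $\cD P=0$.
\end{claim}

\begin{proof}
The polynomial $\cD P$ has degree at most $d+\eta sn$. By \eqref{eq:local}, it has multiplicity at least $\sigma\ge(1-\eta)s$ at all but at most $\eta n^m$ points of $I$. By robustness it is zero.
\end{proof}

Call $\va$ \emph{degenerate} for $\cD$ if $\mult(B_\ve,\va)\ge\sigma$ for every $\ve$.

\begin{claim}\label{clm:test}
A non-zero operator has at most $2\gamma n^m$ degenerate points in $T^m$. If $\va$ is not degenerate, then the linear map $\cD_\va$ is non-zero.
\end{claim}

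\begin{proof}
The first statement is \eqref{eq:dkss} for a non-zero coefficient $B_\ve$, together with $\sigma\ge s/2$. For the second, choose $\ve_0$ to minimize $\mu=\mult(B_{\ve_0},\va)$, so that $\mu<\sigma$. Apply $\cD_\va$ to the symbol $\vz^{\ve_0}$. The term with $\ve=\ve_0$ is $B_{\ve_0}(\va+\vz)$, which has order exactly $\mu$. Every other term is zero or has order at least $\mu+1$. So the sum is non-zero modulo $\langle\vz\rangle^\sigma$.
\end{proof}

\subsection{Description of the decoder}

Set
\[
K=\lceil2/\eta\rceil,\qquad\gamma=\frac{\eta}{2K},\qquad r=\lceil m/\gamma\rceil .
\]
The assumption $s\ge Cm^4/\eps^3$ ensures that $r\le\eta s$. Partition $T^m$ into blocks $G_1,\dots,G_K$ whose sizes differ by at most one. Each block has between $n^m/(2K)$ and $\eta n^m$ points.

\begin{algo}[Decoder for random error values]\label{alg:unique}\ \\
\textbf{Input:} a word $f\colon T^m\to\F_{<s}[\vz]$.\\
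\textbf{Output:} a polynomial of degree at most $d$, or $\bot$.
\begin{enumerate}
\item For each $\ell\le K$, find a non-zero operator $\cD^{(\ell)}$ that annihilates $f$ at every point outside $G_\ell$. Use only the symbols outside $G_\ell$ in this computation.
\item \emph{Keep} a point $\va\in G_\ell$ if it is not degenerate for $\cD^{(\ell)}$ and $\cD^{(\ell)}$ annihilates $f$ at $\va$.
\item Find polynomials $\Lambda$ and $\Phi$, not both zero, with $\deg\Lambda\le\eta sn$ and $\deg\Phi\le d+\eta sn$, such that
\[
\Phi(\va+\vz)\equiv\Lambda(\va+\vz)\,f(\va)\pmod{\langle\vz\rangle^s}\qquad\text{for every kept point }\va .
\]
\item Output $\Phi/\Lambda$ if it is a polynomial of degree at most $d$. Otherwise, or if step 3 has no solution, output $\bot$.
\end{enumerate}
\end{algo}

\subsection{Correctness and running time of Algorithm~\ref{alg:unique}}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
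There are $\binom{r+m}{m}\ge(r/m)^m\ge\gamma^{-m}$ multi-indices of order at most $r$. So step 1 succeeds by Claim~\ref{clm:exists}. By Lemma~\ref{lem:robust} we may condition on $I$ and assume that it is $\eta$-robust.

\medskip\noindent\emph{Almost all intact points are kept.}
Claim~\ref{clm:kills} gives $\cD^{(\ell)}P=0$ for each $\ell$. By \eqref{eq:local}, the operator $\cD^{(\ell)}$ then annihilates $f$ at every point of $I$, including those in $G_\ell$. So a point of $I$ is dropped only if it is degenerate. By Claim~\ref{clm:test}, at most $2K\gamma n^m=\eta n^m$ points of $I$ are dropped.

\medskip\noindent\emph{Few errors are kept.}
Let $\zeta=(\eta/2)^m$. Fix $\ell$, and condition also on the symbols outside $G_\ell$. This determines $\cD^{(\ell)}$. The symbols on $G_\ell\setminus I$ are still independent and uniform. By Claim~\ref{clm:test}, each of these points is kept with probability at most $1/|\F|\le1/n\le\zeta/2$. By Hoeffding's inequality, more than $\zeta|G_\ell|$ of them are kept with probability at most $\exp(-\zeta^2|G_\ell|/2)$. So, except with probability $K\exp(-\zeta^2n^m/(4K))$, at most $\zeta n^m$ kept points lie outside $I$. Assume that this is the case.

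\medskip\noindent\emph{The last two steps return $P$.}
We have
\[
\binom{\lfloor\eta sn\rfloor+m}{m}>\frac{(\eta sn)^m}{m!}=\frac{\zeta n^m(2s)^m}{m!}\ge\zeta n^m\binom{s+m-1}{m}.
\]
So some $\Lambda_0\neq0$ of degree at most $\eta sn$ vanishes to order $s$ at every kept point outside $I$. The pair $(\Lambda_0,\Lambda_0P)$ is a solution in step 3.

Now let $(\Lambda,\Phi)$ be any solution. The polynomial $\Phi-\Lambda P$ has degree at most $d+\eta sn$, and it vanishes to order $s$ at every kept point of $I$. By robustness, $\Phi=\Lambda P$. Hence $\Lambda\ne0$ and the output is $P$. After increasing $C$, the two failure probabilities add up to at most $e^{-n/\Gamma}$.

\medskip\noindent\emph{Running time.}
The algorithm solves $K+1\le n$ linear systems and performs one polynomial division, which is also a linear system. The quantities $\binom{r+m}{m}$ and $\binom{2sn+m}{m}$ are both $N^{O(1)}$. So each system has size $N^{O(1)}$.
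\end{proof}

\begin{remark}
The proof uses only that the erroneous symbols are independent, and that each lies in any fixed proper subspace with probability at most $\zeta/2$. The theorem holds for all such noise, including over infinite fields.
\end{remark}

\section{List decoder for arbitrary error values}\label{sec:list}

\subsection{Description of the list decoder}

In this section we use operators with $\gamma=\eta$ and $r=\kappa:=\lceil\eta^{-m}\rceil$. The assumption $s\ge(m/\eps)^{Cm}$ ensures that $m\le r\le\eta s$.

\begin{algo}[List decoder for arbitrary error values]\label{alg:list}\ \\
\textbf{Input:} a word $f\colon T^m\to\F_{<s}[\vz]$.\\
\textbf{Output:} a list of polynomials of degree at most $d$.
\begin{enumerate}
\item Compute the space of operators that annihilate $f$ at every point of $T^m$.
\item Compute the space $V$ of polynomials $h\in\F_{\le d}[\vx]$ with $\cD h=0$ for all these operators.
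\item For each tuple $(\va_1,\dots,\va_\kappa)$ of grid points, check whether exactly one $h\in V$ satisfies $\enc(h)(\va_i)=f(\va_i)$ for all $i$. If so, give $h$ one vote.
\item Output all polynomials with at least $(\eta n^m)^\kappa$ votes.
\end{enumerate}
\end{algo}

\subsection{Analysis of the list decoder}

We need the standard criterion for generalized Wronskians, which is also used in~\cite{BHKSu}. We include its short proof.

\begin{lemma}\label{lem:wronskian}
Let $\F$ have characteristic zero or greater than $d$. If $h_1,\dots,h_\kappa\in\F_{\le d}[\vx]$ are linearly independent, then $\det(\partial_{\ve_i}h_j)_{i,j}\ne0$ for some multi-indices $\ve_1,\dots,\ve_\kappa$ of order less than $\kappa$.
\end{lemma}

\begin{proof}
After a change of basis, the $h_j$ are monic with distinct leading monomials $\vx^{\vc_j}$ in some monomial order. The vectors $\vc_j\in\{0,\dots,d\}^m$ remain distinct in $\F^m$. Write $\binom{\vc}{\ve}=\prod_k\binom{c_k}{e_k}$. The coefficient of $\vx^{\vc_1+\dots+\vc_\kappa}$ in $\det(\vx^{\ve_i}\partial_{\ve_i}h_j)$ is $\det\bigl(\binom{\vc_j}{\ve_i}\bigr)$. So it suffices to show that the functions $\vc\mapsto\binom{\vc}{\ve}$ with $|\ve|<\kappa$ span all functions on $\{\vc_1,\dots,\vc_\kappa\}$.

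By the assumption on the characteristic, their span contains every polynomial in $\vc$ of total degree less than $\kappa$ and individual degree at most $d$. Fix $j$. For each $j'\ne j$, choose a coordinate in which $\vc_{j'}$ differs from $\vc_j$, and take the linear factor in that coordinate that vanishes at $\vc_{j'}$. The product of the distinct factors so obtained is such a polynomial. It vanishes at every $\vc_{j'}$ with $j'\neq j$, and not at $\vc_j$.
\end{proof}

\begin{claim}\label{clm:dim}
For every input $f$, we have $\dim V<\kappa$.
\end{claim}

\begin{proof}
Suppose that $h_1,\dots,h_\kappa\in V$ are linearly independent, and take $\ve_1,\dots,\ve_\kappa$ from Lemma~\ref{lem:wronskian}. These multi-indices are distinct. By Claim~\ref{clm:exists}, a non-zero operator $\sum_iB_{\ve_i}\partial_{\ve_i}$ annihilates $f$ at every point. By the definition of $V$, we get $\sum_iB_{\ve_i}\partial_{\ve_i}h_j=0$ for all $j$. This contradicts the non-vanishing of the determinant.
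\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
There are $n^{m\kappa}$ tuples. So the algorithm runs in time $n^{m\kappa}N^{O(1)}$ and outputs at most $\eta^{-\kappa}$ polynomials. By Lemma~\ref{lem:robust}, it remains to show that if $I$ is $\eta$-robust and $f=\enc(P)$ on $I$, then $P$ is output. Claim~\ref{clm:kills} gives $P\in V$.

We count the votes for $P$ by choosing $\va_1,\dots,\va_\kappa\in I$ one at a time. Let $V_i$ be the space of those $h\in V$ whose encodings vanish at $\va_1,\dots,\va_i$. If $V_i$ contains some $h\ne0$, then robustness gives more than $\eta n^m$ points of $I$ at which $\enc(h)$ is non-zero. Each of these choices of $\va_{i+1}$ lowers the dimension. If $V_i=0$, then any point of $I$ will do, and $|I|>\eta n^m$ by robustness applied to the polynomial $1$.

By Claim~\ref{clm:dim}, we obtain at least $(\eta n^m)^\kappa$ tuples with $V_\kappa=0$. For each of them, $P$ is the only member of $V$ that agrees with $f$ on the tuple. So $P$ receives enough votes.
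\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AS} E.~Abbe and C.~Sandon. A proof that Reed-Muller codes achieve Shannon capacity on symmetric channels. FOCS 2023.

\bibitem{BHKSh} S.~Bhandari, P.~Harsha, M.~Kumar and A.~Shankar. Algorithmizing the multiplicity Schwartz-Zippel lemma. \emph{TheoretiCS}, 2025. Preliminary version in SODA 2023. arXiv:2111.11072.

\bibitem{BHKSu} S.~Bhandari, P.~Harsha, M.~Kumar and M.~Sudan. Decoding multivariate multiplicity codes on product sets. STOC 2021.

\bibitem{BKY} D.~Bleichenbacher, A.~Kiayias and M.~Yung. Decoding of interleaved Reed Solomon codes over noisy data. ICALP 2003.

\bibitem{BCPZZ} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang and K.~Z.~Zheng. Algorithmic list decoding of Reed-Solomon codes up to capacity. arXiv:2609.08005, 2026.

\bibitem{CP} F.~Campana and T.~Peternell. Algebraicity of the ample cone of projective varieties. \emph{J. Reine Angew. Math.} 407, 1990.

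\bibitem{CS} D.~Coppersmith and M.~Sudan. Reconstructing curves in three (and higher) dimensional space from noisy data. STOC 2003.

\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. \emph{SIAM J. Comput.} 42(6), 2013.

\bibitem{Ful} W.~Fulton. \emph{Intersection Theory}. Second edition, Springer, 1998.

\bibitem{GW} V.~Guruswami and C.~Wang. Linear-algebraic list decoding for variants of Reed-Solomon codes. \emph{IEEE Trans. Inform. Theory} 59(6), 2013.

\bibitem{HKS} P.~Harsha, M.~Kumar and R.~Saptharishi. Reed-Solomon codes at capacity: algorithmic list-decoding and proximity gaps. arXiv:2610.08610, 2026.

\bibitem{Iar} A.~Iarrobino. Inverse system of a symbolic power III: thin algebras and fat points. \emph{Compositio Math.} 108, 1997.

\bibitem{Jer} F.~G.~Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed-Solomon codes. arXiv:2609.05870, 2026.

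\bibitem{KK} J.~Y.~Kim and S.~Kopparty. Decoding Reed-Muller codes over product sets. \emph{Theory of Computing} 13(21), 2017.

\bibitem{Kle} S.~L.~Kleiman. Toward a numerical theory of ampleness. \emph{Ann. of Math.} 84, 1966.

\bibitem{Kop} S.~Kopparty. List-decoding multiplicity codes. \emph{Theory of Computing} 11, 2015.

\bibitem{KRSW} S.~Kopparty, N.~Ron-Zewi, S.~Saraf and M.~Wootters. Improved list decoding of folded Reed-Solomon and multiplicity codes. \emph{SIAM J. Comput.} 52(3), 2023.

\bibitem{KSY} S.~Kopparty, S.~Saraf and S.~Yekhanin. High-rate codes with sublinear-time decoding. \emph{J. ACM} 61(5), 2014.

\bibitem{KKMPSU} S.~Kudekar, S.~Kumar, M.~Mondelli, H.~D.~Pfister, E.~\c{S}a\c{s}o\u{g}lu and R.~Urbanke. Reed-Muller codes achieve capacity on erasure channels. \emph{IEEE Trans. Inform. Theory} 63(7), 2017.

\bibitem{Laz} R.~Lazarsfeld. \emph{Positivity in Algebraic Geometry I}. Springer, 2004.

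\bibitem{Nag} M.~Nagata. On the 14-th problem of Hilbert. \emph{Amer. J. Math.} 81, 1959.

\bibitem{RP} G.~Reeves and H.~D.~Pfister. Reed-Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity. \emph{IEEE Trans. Inform. Theory} 70(2), 2024.

\bibitem{SSV} R.~Saptharishi, A.~Shpilka and B.~L.~Volk. Efficiently decoding Reed-Muller codes from random errors. \emph{IEEE Trans. Inform. Theory} 63(4), 2017.

\bibitem{VC} V.~N.~Vapnik and A.~Ya.~Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. \emph{Theory Probab. Appl.} 16(2), 1971.

\bibitem{WB} L.~R.~Welch and E.~R.~Berlekamp. Error correction for algebraic block codes. US Patent 4,633,470, 1986.

\end{thebibliography}

\end{document}
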